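\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Maslov phases for degenerate periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The relation between the Conley--Zehnder index and the Maslov phase of the trace formula is extended to periodic orbits which need not be regular, isolated or part of a clean family. Up to nullity three, the index still controls the phase, and orbits of equal nullity and index cannot cancel. This bound is optimal: two closed geodesics of nullity four and equal index can cancel to all orders. In nullity six a single isolated closed geodesic can cancel itself, leaving the wave trace smooth at its length.
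\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Let $H$ be a Hamiltonian on a symplectic manifold $(Q,\omega)$, and let $E$ be a regular value of $H$. Let $\gamma$ be a trajectory of energy $E$ which closes up after a time $T>0$, not necessarily the least one. Its {\em nullity} $\nu(\gamma)$ is the dimension of the fixed space of the linear Poincar\'e map $P(T)$. Orbits of nullity zero are called {\em regular}.

Meinrenken \cite{M,M92} extended the Conley--Zehnder index \cite{CZ} to regular orbits in any $Q$. For $Q=T^*X$ he identified it with the Maslov phase in the formulas of Gutzwiller \cite{G} and Duistermaat--Guillemin \cite{DG}; clean families are treated in \cite{M94}. It follows that regular orbits with the same action and the same index modulo 4 cannot cancel. A general degenerate orbit contributes a degenerate oscillatory integral, see Popov \cite{P}, whose size and argument depend on nonlinear terms. The index is still defined \cite{RS}, but it is not evident that it says anything about the trace.

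We determine how far it does. Only smoothness of $H$ is assumed, and $\la=1/h$.
\begin{itemize}
\item[R1] Every periodic orbit contributes $e^{-i\pi\ind(\gamma)/2}$ times an oscillatory integral with vanishing Hessian and positive leading amplitude (Theorem \ref{t1}).
\item[R2] Orbits of the same action, the same nullity $\nu\le3$ and the same index modulo 4 give a trace which is not $o(\la^{\nu/6})$. Its Abel mean has asymptotically the phase $e^{-i\pi\alpha/2}$ with $|\alpha-\ind|\le\nu/3$. There is also a criterion for mixed indices and nullities (Theorem \ref{t2}).
\item[R3] In every dimension $\ge3$, two closed geodesics of nullity four and equal index can cancel completely (Theorem \ref{t3}). So the bound in R2 is optimal.
\item[R4] In every dimension $\ge4$, the wave trace can be smooth at a length carried by just one closed geodesic, of nullity six (Theorem \ref{t4}). On a surface this is impossible, by R2.
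\end{itemize}

The new results are R2--R4. Statement R1 is a reduction of the kind found in \cite{P}, with the constant phase identified; we obtain it from broken trajectories, following Colin de Verdi\`ere \cite{CdV}. The positivity behind R2 is classical for decay exponents below 1, see \cite{AGV}, and conditions against rapid decrease were given by Soga \cite{S}. Nullity three is the borderline case. Li, Wu and Zhou \cite{LWZ} recently used positivity to detect a shortest closed geodesic of a three-manifold when it is shorter than the conjugate radius.

In the opposite direction, Koval and Vig \cite{KV} obtained cancellation to any finite order for convex billiards, using many regular orbits with {\em different} indices. The term {\em silent} is theirs, and like them we solve for jets; compare also Klingenberg--Takens \cite{KT}. The self-cancellation in R4 comes from a hyperbolic cubic and is akin to a Petrowsky lacuna \cite{ABG}. For other vanishing leading coefficients see \cite{DNS}. By Jeddi's theorem \cite{J}, an analytic isolated critical point is detected by {\em some} amplitude; here the amplitude is dictated by the Laplacian.

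\section{Oscillatory Integrals with Vanishing Hessian}

Let $f(s,z)$ be smooth and real, where $s$ runs through an interval or a circle and $z\in\R^\nu$. Assume $f=O(|z|^3)$. Let $a\sim\sum_{k\ge0}\la^{-k}a_k(s,z)$ be a smooth amplitude with support in a fixed compact set. Put
\[
I(\la)=\int e^{i\la f}a\,ds\,dz,\qquad
I_p(\eps)=\int_1^\infty\la^{p-1}e^{-\eps\la}I(\la)\,d\la .
\]
The letters $c,C$ denote positive constants.

\begin{prop}\label{p1} (Positivity of Abel means.)
Suppose that $a_0\ge0$, that $a_0(0,0)>0$, and that $a$ is supported in a sufficiently small neighbourhood of the origin, depending on $f$. For small $\eps>0$ the following hold.
\begin{enumerate}
\item If $p<0$, then $I_p$ is bounded.
\item If $0\le p<1$ and $|\vartheta|+p\le1$, then $\re(e^{i\pi\vartheta/2}I_p)\ge-C$.
\item If $p=\nu/3$ and $|\vartheta|+p<1$, then $\re(e^{i\pi\vartheta/2}I_p)\ge c\log(1/\eps)$.
\item If $\nu=3$, then $\re I_1\ge c\log(1/\eps)$.
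\end{enumerate}
\end{prop}

\begin{proof}
The first statement is clear. For $p<1$, replacing $a$ by $a_0$ changes $I_p$ by $O(1)$. Integration in $\la$ then gives
\[
I_p=\Gamma(p)\int a_0\,(\eps-if)^{-p}+O(1)\quad(0<p<1),\qquad
I_0=-\int a_0\log(\eps-if)+O(1).
\]
Since $|\arg(\eps-if)|<\pi/2$, statement 2 follows. Under the hypothesis of 3 with $\nu>0$, the real part is at least
\[
c\int_{|z|<c}(\eps+|z|^3)^{-\nu/3}dz-C\ge c\log(1/\eps).
\]
For $\nu=0$ we have $f=0$, and the formula for $I_0$ suffices.

For 4, keeping the term $a_1$ gives
\begin{equation}\label{e1}
\re I_1\ge\int\frac{a_0\,\eps}{\eps^2+f^2}-C\int_{\operatorname{supp}a}\big|\log(\eps+|f|)\big|-C .
\end{equation}
Let $U$ be a neighbourhood of the origin on which $a_0\ge c$. The first term is at least $c\,v(\eps)/\eps$, where $v(\eps)$ is the volume of $\{|f|\le\eps\}\cap U$. We claim that
\[
v(\eps)\ge c\,\eps\log(1/\eps).
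\]
Let $f_3(s,\cdot)$ be the cubic term of $f$. If it vanishes for all $s$ near $0$, then $v(\eps)\ge c\eps^{3/4}$. Otherwise there are a unit vector $e$ and an interval of values of $s$, arbitrarily close to $0$, on which $f_3(s,e)\ge c$. For $y\perp e$ of small length $r$, the function $t\mapsto f(s,y+te)$ has a zero in $[-Cr,Cr]$. Its derivative on $[-2Cr,2Cr]$ is $O(r^2)$. So for $r\ge\eps^{1/3}$ we have $|f|\le\eps$ on an interval of length $c\eps/r^2$. Integration over $y\in\R^2$ proves the claim.

If $\{f=0\}$ has positive measure in every neighbourhood of the origin, the first term of (\ref{e1}) is at least $c/\eps$, and the second is $O(\log(1/\eps))$. If not, this set is null on a small enough support, and the second term is $o(\log(1/\eps))$ by dominated convergence. In both cases 4 follows.
\end{proof}

The examples will have phases satisfying the following condition, for some $m\ge3$.
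\begin{itemize}
\item[$(*_m)$] $f=f_m+O(|z|^{m+1})$, where each $f_m(s,\cdot)$ is a form of degree $m$ with no real critical point other than $z=0$.
\end{itemize}
For a polynomial $u$ define the {\em moment}
\[
\langle u\rangle_s=\lim_{\eps\to0}\int e^{if_m(s,z)-\eps|z|^2}u(z)\,dz .
\]

\begin{prop}\label{p2} (Asymptotic expansion.)
Assume $(*_m)$, and let $a$ be supported sufficiently close to $z=0$.
\begin{enumerate}
\item If $a=O(|z|^l)$ is independent of $\la$, then $I=O(\la^{-(\nu+l)/m})$.
\item One has $I\sim\sum_{j\ge0}c_j\la^{-(\nu+j)/m}$. The series is obtained by expanding $e^{i\la(f-f_m)}a$ in powers of $z$, and replacing $\int e^{i\la f_m}u\,dz$ by $\la^{-(\nu+D)/m}\langle u\rangle_s$ for each form $u$ of degree $D$.
\item If $a_k$ takes values in $i^k\R$ for all $k$, then $c_j$ is a finite sum of terms $i^k\int\langle u\rangle_s\,ds$, where $k\in\Z$ and $u(s,\cdot)$ is a real form of degree $j-mk$.
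\end{enumerate}
The estimates are locally uniform in smooth parameters.
\end{prop}

\begin{proof}
On a shell $|z|\sim r$ the rescaled phase is $\la r^m(f_m+O(r))$, which has no critical point. Integration by parts bounds the contribution of the shell by $C_Kr^{\nu+l}(1+\la r^m)^{-K}$ for every $K$. Summing over dyadic $r$ gives 1. The same bound for $f_m$ and large $r$ shows that the moments exist, and that
\[
\int e^{i\la f_m}u\chi\,dz=\la^{-(\nu+D)/m}\langle u\rangle_s+O(\la^{-\infty})
\]
for any cutoff $\chi$ equal to 1 near $0$.

Now apply Taylor's formula in $\kappa$ to the integral with phase $f_m+\kappa(f-f_m)$. By 1, the remainder of order $K$ is $O(\la^{-(\nu+K)/m})$. Expanding the remaining amplitudes in $z$ and using 1 again proves 2. In case 3, every term of the expansion is a real form times $(i/\la)^k$ with $k\in\Z$, and the assertion follows by comparing powers of $\la$.
\end{proof}

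\begin{prop}\label{p3} (Two special forms.)
Assume that $a_k$ takes values in $i^k\R$ for all $k$.
\begin{enumerate}
\item Let $\nu=m=4$ and $\pm f_4>0$ for $z\ne0$. For a form $u$ of degree $D$,
\begin{equation}\label{e2}
\langle u\rangle_s=\tfrac14\Gamma(1+\tfrac D4)\,e^{\pm i\pi(4+D)/8}\int_{S^3}u\,|f_4|^{-1-D/4}.
\end{equation}
Moreover $c_j\in e^{\pm i\pi(4+j)/8}\R$, and $c_j=0$ for odd $j$.
\item Let $\nu=6$, write $z=(w,z')\in\R\times\R^5$, and let
\begin{equation}\label{e3}
f_3=w\,(|z'|^2-w^2).
\end{equation}
Then $(*_3)$ holds, and $\langle w^D\rangle\ne0$ unless $3$ divides $D$. Moreover $c_j\in i^j\R$, and $c_j=0$ whenever $3$ divides $j$. In particular $c_0=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Formula (\ref{e2}) is obtained in polar coordinates. It vanishes for odd $D$, and the rest of 1 follows from Proposition \ref{p2}.3.

The gradient $(|z'|^2-3w^2,\,2wz')$ of (\ref{e3}) vanishes only at $0$. Gaussian integration in $z'$ gives
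\[
\langle w^D\rangle=\lim_{\eps\to0}\pi^{5/2}\int_\R(\eps-iw)^{-5/2}w^De^{-iw^3-\eps w^2}dw .
\]
Substitute $w=i\xi$. Deform the path into a contour $\mathcal C$ which runs from $e^{2\pi i/3}\infty$ to $e^{-2\pi i/3}\infty$ and passes to the right of $0$. We may then put $\eps=0$. For $\re\sigma>0$, and hence by analytic continuation for all $\sigma$,
\[
\int_{\mathcal C}\xi^{3\sigma-1}e^{-\xi^3}d\xi=-\tfrac{2i}3\,\Gamma(\sigma)\sin2\pi\sigma .
\]
Taking $\sigma=D/3-1/2$, which is never an integer, we obtain
\[
\langle w^D\rangle=-\tfrac23\,\pi^{5/2}\,i^D\,\Gamma\big(\tfrac D3-\tfrac12\big)\sin\tfrac{2\pi D}3 .
\]
This vanishes exactly when $3\mid D$.

Averaging over $O(5)$ reduces any moment to moments of monomials $w^l|z'|^{2r}$. Integration by parts in $w$ gives
\[
\langle w^l|z'|^{2r}\rangle=3\langle w^{l+2}|z'|^{2r-2}\rangle+il\,\langle w^{l-1}|z'|^{2r-2}\rangle\qquad(r\ge1),
\]
which preserves the degree modulo 3. So {\em all} forms of degree divisible by 3 have moment zero. Finally, the substitution $z\mapsto-z$ shows that a real form of degree $D$ has its moment in $i^D\R$. Proposition \ref{p2}.3 completes the proof.
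\end{proof}

\section{The index of degenerate trajectories}

For a path of symplectic matrices starting at the identity, let $\mu\in\frac12\Z$ be the intersection number of its graph with the diagonal \cite{M,RS}. Signs are chosen so that positive definite Hamiltonians cross positively. We use the following facts from \cite{RS}. The intersection number is additive and is invariant under homotopies with fixed ends. A crossing with nondegenerate crossing form is isolated, and at an end point it contributes half its signature.

Let $L$ be a Lagrangian subbundle of $TQ$ along the curve $\gamma^\sharp=\gamma(\R)$. Choose a vector field $Y$ along $\gamma^\sharp$ with $dH(Y)=1$. The symplectic complement of the span of $X_H$ and $Y$ is isomorphic to $\mathcal N=\ker dH/\R X_H$. Together with $X_H$ and $Y$, a symplectic trivialization of $\mathcal N$ trivializes $TQ$ along $\gamma^\sharp$. The linearized flow on $\mathcal N$ becomes a path $P(t)$, $0\le t\le T$, and $L$ becomes a loop with Maslov index $\operatorname{Mas}(L)$. Set
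\[
\ind(\gamma,L)=\mu(P(\cdot))-\operatorname{Mas}(L)\in\tfrac12\Z .
\]

\begin{prop}\label{p4} (Properties of the index.)
\begin{enumerate}
\item The index does not depend on the choices, and for regular orbits it is that of \cite{M}.
\item Let $K\ge0$ vanish on $\gamma^\sharp$, with Hessian positive definite transversally to $\gamma^\sharp$. For small $\delta>0$, the curve $\gamma$ is a regular orbit of $H\pm\delta K$, of index $\ind(\gamma,L)\pm\nu(\gamma)/2$.
\end{enumerate}
\end{prop}

\begin{proof}
The admissible $Y$ form a convex set, and a change of trivialization adds the same even integer to both terms. For a regular orbit, take $Y$ tangent to the orbit cylinder to get the formula of \cite{M}.

The perturbation leaves $X_H$ and $dH$ unchanged along $\gamma$. It adds $\frac\delta2K''$ to the quadratic Hamiltonian on $\mathcal N$. So the path $\delta\mapsto P_\delta(T)$ has, at $\delta=0$, the crossing form
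\[
v\mapsto\int_0^TK''(P(t)v,P(t)v)\,dt
\]
on $\ker(P(T)-1)$. This form is positive definite, which gives 2.
\end{proof}

From now on $Q=T^*X$, where $X$ is a closed manifold of dimension $n$. We take $L$ vertical and write $\ind(\gamma)$. For a closed geodesic, $\ind(\gamma)-\nu(\gamma)/2$ is the Morse index, cf.\ \cite{D}.

Let $\hat H$ be a self-adjoint elliptic semiclassical pseudodifferential operator on half-densities. We assume that its symbol has an expansion in integer powers of $h$, that its principal symbol $H$ tends to $\infty$ at infinity, and that its subprincipal symbol vanishes. Denote its eigenvalues by $E_j$, and put $U(t)=e^{-i\la t\hat H}$. Let $\psi\in C_c^\infty(\R)$ be nonnegative and equal to 1 near $E$. Let $\hat\rho\in C_c^\infty(0,\infty)$ and $\rho(u)=\frac1{2\pi}\int e^{itu}\hat\rho(t)\,dt$. The trace in question is
\[
Z(\la)=\sum_j\psi(E_j)\,\rho\big(\la(E-E_j)\big).
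\]
It is the case $A(t)=\hat\rho(t)\psi(\hat H)$ of
\[
Z_A(\la)=\frac1{2\pi}\int e^{i\la tE}\tr\big(U(t)A(t)\big)\,dt,
\]
where $A(t)$ is a smooth family of pseudodifferential operators with compactly supported symbol $\sum\la^{-k}A_k(t,q)$.

We use two known facts. First, $Z_A=O(\la^{-\infty})$ if the support of the symbol contains no pair $(t,q)$ with $q$ a $t$-periodic point of energy $E$. Second, let $\gamma$ be {\em regular}, with action $S=\oint_\gamma\xi\,dx$, and let the symbol be supported near $(T,q)$, where $q\in\gamma^\sharp$. Then the contribution of $\gamma$ is \cite{M92,M94}
\begin{equation}\label{e4}
Z_A=\frac{e^{i\la S-i\pi\ind(\gamma)/2}}{2\pi\,|\det(1-P(T))|^{1/2}}\int_{\gamma^\sharp}A_0(T,\gamma(t))\,dt+O(\la^{-1}).
\end{equation}

\begin{theo}\label{t1}
Let $\gamma$ be any periodic orbit, with nullity $\nu$ and action $S$, and let $q\in\gamma^\sharp$. There is a smooth real function $f(s,z)=O(|z|^3)$ near the origin of $\R\times\R^\nu$ such that, for all $A$ with symbol supported sufficiently near $(T,q)$,
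\begin{equation}\label{e5}
Z_A=e^{i\la S-i\pi\ind(\gamma)/2}\,\la^{\nu/2}\int e^{i\la f}a\,ds\,dz+O(\la^{-\infty}).
\end{equation}
Here $a\sim\sum\la^{-k}a_k$, and the support of $a$ shrinks to the origin with that of $A$. If $A_0\ge0$ and $A_0(T,q)>0$, then $a_0\ge0$ and $a_0(0,0)>0$.
\end{theo}

\begin{proof}
For small $\tau$, microlocally in a coordinate chart, $U(\tau)$ has the kernel
\[
(\la/2\pi)^n\int e^{i\la(\varphi(\tau,x,\eta)-x'\eta)}\,b(\tau,x,\eta,\la)\,d\eta ,
\]
see \cite[Ch.~10]{Z}. Here $\partial_\tau\varphi+H(x,\partial_x\varphi)=0$ and $\varphi(0,x,\eta)=x\eta$. The amplitude $b$ solves the transport equations with initial value 1, and its leading term is $|\det\partial_x\partial_\eta\varphi|^{1/2}>0$.

Write $U(t)=U(t/N)^N$ with $N$ large. Between the factors insert nonnegative microlocal cutoffs equal to 1 near the successive points of $\gamma$. This yields
\begin{gather}
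Z_A=\frac1{2\pi}\Big(\frac\la{2\pi}\Big)^{nN}\int e^{i\la\Phi}B\,dt\prod_jdx_j\,d\eta_j+O(\la^{-\infty}),\label{e6}\\
\Phi=Et+\sum_{j\in\Z/N}\big(\varphi_j(t/N,x_{j+1},\eta_j)-x_j\eta_j\big),\nonumber
\end{gather}
where the $j$-th term is written in the $j$-th chart. The leading term of $B$ is $A_0$ times a nonnegative function which is positive near the point given by $(T,q)$.

The variables $(t/N,x_{j+1},\eta_j)$ determine a trajectory segment $\sigma_j$, with initial momentum $\eta_j$ and final position $x_{j+1}$. The components of $d\Phi$ are the difference between $E$ and the mean energy of the segments, and the jumps in position and momentum between consecutive segments. Hence critical points correspond to periodic points of energy $E$, and critical values are actions. Linearizing, the kernel of $\Phi''$ is identified with the space of $v\in\ker dH$ which the linearized flow returns to $v$ modulo $X_H$. It has dimension $\nu+1$. If $H$ depends on a parameter, differentiating the Hamilton--Jacobi equation gives
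\begin{equation}\label{e7}
\dot\Phi=-\sum_j\int_{\sigma_j}\dot H\,d\tau .
\end{equation}

Moving $q$ along $\gamma$ gives a curve of critical points, along which $\Phi''$ has constant rank. Choose coordinates $(s,z,\zeta)$ in which this curve is $z=\zeta=0$ and the kernels are spanned by $\partial_s$ and $\partial_z$. There are $2nN-\nu$ variables $\zeta$, and $\Phi''_{\zeta\zeta}$ is nondegenerate, say of signature $\sigma$. The critical point in $\zeta$ satisfies $\zeta(s,z)=O(|z|^2)$. Therefore
\[
f(s,z)=\Phi(s,z,\zeta(s,z))-S=O(|z|^3).
\]
Stationary phase in $\zeta$ \cite[Sec.~7.7]{H} gives (\ref{e5}) and the assertions on $a$, with the factor $e^{i\pi\sigma/4}$ in place of $e^{-i\pi\ind(\gamma)/2}$.

To identify this factor, replace $H$ by $H+\delta K$ as in Proposition \ref{p4}. By (\ref{e7}), the $\delta$-derivative of $\Phi''$ is negative definite on the $z$-directions. So for small $\delta>0$ the Hessian in $(z,\zeta)$ is nondegenerate, of signature $\sigma-\nu$. Comparing stationary phase with (\ref{e4}) and using Proposition \ref{p4}, we get
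\[
e^{i\pi(\sigma-\nu)/4}=e^{-i\pi(\ind(\gamma)+\nu/2)/2},
\]
which is the required identity.
\end{proof}

\section{The Maslov phase for small nullity}

Fix $S$, and let $\mathcal P$ be the set of periodic orbits with energy $E$, action $S$ and period in the support of $\hat\rho$. We assume that $\mathcal P$ is not empty, that $\hat\rho\ge0$, and that $\hat\rho>0$ at the periods of these orbits. The set $\mathcal P$ may be infinite, and other actions may accumulate at $S$.

Let $\gamma_0\in\mathcal P$ have maximal nullity $\nu_0$, and put $\beta=\nu_0/6$. Define the Abel mean of the trace and the {\em window} of an orbit by
\begin{gather*}
M(\eps)=\int_1^\infty Z(\la)\,e^{-i\la S-\eps\la}\,\la^{-\beta-1}d\la,\\
J(\gamma)=\{\alpha\in\R:\ |\alpha-\ind(\gamma)|\le\nu(\gamma)/2-\beta\}.
\end{gather*}
A window may be empty.

\begin{theo}\label{t2}
Suppose that $\nu_0\le3$ and that, for some real $\alpha$, all windows lie in $[\alpha-1,\alpha+1]+4\Z$. If $\nu_0<3$, suppose also that $J(\gamma_0)\subset(\alpha-1,\alpha+1)+4\Z$. Then for small $\eps$
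\[
\re\big(e^{i\pi\alpha/2}M(\eps)\big)\ge c\log(1/\eps).
\]
In particular $\limsup_{\la\to\infty}\la^{-\beta}|Z(\la)|>0$.
\end{theo}

\begin{proof}
Split $\hat\rho(t)\psi(\hat H)$ by a finite partition of unity in $(t,q)$. Each member is supported in a small neighbourhood of a centre $(T,q)$ and is positive at that centre. We take one of the centres on $\gamma_0$.

If a centre is not a periodic point of energy $E$, its piece is $O(\la^{-\infty})$. If it lies on an orbit of action $S'\ne S$, then $S'+f-S$ is bounded away from zero on the support in (\ref{e5}). Expanding $a$ and integrating by parts in $\la$ shows that this piece contributes $O(1)$ to $M$.

A centre on an orbit $\gamma\in\mathcal P$ contributes $e^{i\pi\vartheta/2}I_p(\eps)+O(1)$ to $e^{i\pi\alpha/2}M$, where
\[
p=\nu(\gamma)/2-\beta\le\nu_0/3,\qquad\vartheta\equiv\alpha-\ind(\gamma)\pmod4 .
\]
If $p\ge0$, the hypothesis lets us choose $\vartheta$ with $|\vartheta|+p\le1$. The value $p=1$ occurs only for $\nu(\gamma)=3$, and then $\vartheta=0$. By Proposition \ref{p1}, every piece has real part bounded below. The piece on $\gamma_0$ has $p=\nu_0/3$, so its real part is at least $c\log(1/\eps)$.

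Finally, $Z=o(\la^\beta)$ would imply $M=o(\log(1/\eps))$.
\end{proof}

\begin{cor}\label{c1}
Suppose that all orbits in $\mathcal P$ have the same nullity $\nu\le3$ and the same index modulo $4$. Then $Z$ is not $o(\la^{\nu/6})$, and for $\gamma\in\mathcal P$
\[
\limsup_{\eps\to0}\Big|\arg\big(e^{i\pi\ind(\gamma)/2}M(\eps)\big)\Big|\le\frac{\pi\nu}6 .
\]
\end{cor}

Indeed, for $\nu<3$ the theorem applies to every $\alpha$ with $|\alpha-\ind(\gamma)|<1-\nu/3$, and for $\nu=3$ it applies to $\alpha=\ind(\gamma)$.

Now let $X$ be Riemannian, let $\la_j^2$ be the eigenvalues of its Laplacian $\Delta\ge0$, and let $\mathcal W(t)=\sum e^{-it\la_j}$ be the wave trace. Take $E=1$, and take for $\hat H$ a smooth increasing function of $h^2\Delta$ which equals $h\sqrt\Delta$ near this energy. Then action, period and length coincide. Up to $O(\la^{-\infty})$, the trace $Z$ equals
\[
\mathcal W_\rho(\la)=\sum_j\rho(\la-\la_j)=\frac1{2\pi}\int e^{i\la t}\hat\rho(t)\mathcal W(t)\,dt .
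\]

\begin{cor}\label{c2}
Let $\ell$ be the length of a closed geodesic. If all closed geodesics of length $\ell$ have the same nullity $\nu\le3$ and the same Morse index modulo $4$, then $\mathcal W$ is singular at $\ell$. On a surface, where $\nu\le2$, this applies to every length carried by a single closed geodesic and its reverse.
\end{cor}

\section{Silent closed geodesics}

In this section geodesics are counted up to orientation.

\begin{theo}\label{t3}
Every closed manifold of dimension $n\ge3$ has a smooth metric with the following properties. The length $2\pi$ is isolated in the length spectrum and is carried by exactly two closed geodesics. These have nullity four, the same linearized flow and the same index. The wave trace is smooth near $2\pi$.
\end{theo}

\begin{theo}\label{t4}
Let $r_j$ be arbitrary real numbers, indexed by the positive integers not divisible by $3$. Every closed manifold of dimension $n\ge4$ has a smooth metric for which $2\pi$ is isolated in the length spectrum and is carried by exactly one closed geodesic $\gamma$, of nullity six, with
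\[
\mathcal W_\rho(\la)\sim e^{2\pi i\la-i\pi\ind(\gamma)/2}\sum_{3\nmid j}r_j\,i^j\,\la^{1-j/3}
\]
whenever $\hat\rho$ is supported near $2\pi$ and equals $1$ in a neighbourhood of $2\pi$. The linearized flow along $\gamma$ does not depend on the $r_j$. If all $r_j$ vanish, the wave trace is smooth near $2\pi$.
\end{theo}

In particular, the leading term can have each of the four phases $\pm1,\pm i$ with one and the same linearized flow. No index defined by that flow can be the Maslov phase of such orbits.

Both theorems use the same model. Let $\nu$ be 4 or 6, and let $n>\nu/2$. Near the circle $y=0$ in $(\R/2\pi\Z)\times\R^{n-1}$, consider
\begin{gather*}
g=\frac{d\theta^2}{1+2V}+|dy|^2,\qquad V(\theta,y)=V_2(y)+O(|y|^3),\\
V_2=\frac12\sum_{k\le\nu/2}\omega_k^2y_k^2-\frac12\sum_{k>\nu/2}y_k^2,\qquad\omega_k=4^{k-1}.
\end{gather*}
We take $\hat H=\frac12h^2\Delta$ and $E=\frac12$, so that $H=\frac12(1+2V)\xi_\theta^2+\frac12|\xi_y|^2$. The circle is a closed geodesic $\gamma$ with $T=S=2\pi$. Its Jacobi equation is $\ddot y=-V_2''y$, with the periodic solutions
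\[
y_k(t;z)=z_{2k-1}\cos\omega_kt+z_{2k}\sin\omega_kt\quad(k\le\nu/2),\qquad z\in\R^\nu,
\]
the other components being zero. Thus $\gamma$ has nullity $\nu$, and its index does not depend on $V-V_2$. If $W=O(|y|^d)$ has the term $W_d$ of degree $d$ in $y$, put
\[
\overline W(z)=\int_0^{2\pi}W_d\big(t,y(t;z)\big)\,dt .
\]

Use the coordinates $(\theta,y)$ for all charts in (\ref{e6}), and sum over a partition of unity along $\gamma$. This gives a single integral over a neighbourhood of the critical circle. Near that circle, $B$ is just the product of the $N$ factors $b$. The Hessian along the circle depends only on $V_2$, so we can fix the coordinates $(s,z,\zeta)$ once and for all. We take them affine in $(z,\zeta)$ for fixed $s$, with $z$ corresponding to the Jacobi field $y(\cdot\,;z)$. The contribution of $\gamma$ is then
\[
Z_\gamma=e^{2\pi i\la-i\pi\ind(\gamma)/2}\la^{\nu/2}I(\la),
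\]
with $I$ as in Section 1 and $s\in\R/2\pi\Z$.

\begin{prop}\label{p5} (Dependence on the metric.)
\begin{enumerate}
\item The coefficient $a_k$ takes values in $i^k\R$, and $a_0(s,0)>0$ depends only on $V_2$.
\item Adding $W=O(|y|^d)$, $d\ge3$, to $V$ changes $f$ by $-\overline W+O(|z|^{d+1})$.
\item If $V=V_2$, then $f_3=0$. Every real cubic form in $z$ occurs as $f_3$ for a suitable $V$.
\item Assume $(*_m)$ and $d>m$. Adding $W=O(|y|^d)$ to $V$ leaves $c_j$ unchanged for $j<d-m$, and changes $c_{d-m}$ by
\[
-i\int a_0(s,0)\,\langle\overline W\rangle_s\,ds .
\]
\item A change of metric which is flat along $\gamma$ affects neither $(*_m)$ nor any $c_j$.
\end{enumerate}
\end{prop}

\begin{proof}
On half-densities $\hat H=-h^2\mathcal D$, with $\mathcal D=\frac12\partial_jg^{jk}\partial_k+q_0$. The function $q_0$ is real and involves two derivatives of $g$. Writing $b\sim\sum(i/\la)^kb_k$, the transport equations read
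\begin{equation}\label{e8}
\mathcal Tb_k=\mathcal Db_{k-1},\qquad
\mathcal T=\partial_\tau+g^{jl}(\partial_j\varphi)\partial_l+\tfrac12\partial_j(g^{jl}\partial_l\varphi),
\end{equation}
with $b_{-1}=0$. So the $b_k$ are real. The $r$-th term of the stationary phase expansion in $\zeta$ is $(i/\la)^r$ times a real differential operator of order $2r$ applied to the amplitude. Also, $a_0(s,0)$ involves only second derivatives of $\varphi$ on the orbit. This proves 1.

Consider the family $V+\kappa W$, $0\le\kappa\le1$, for which $\dot H=W\xi_\theta^2$. The derivative $\dot f$ is the value of $\dot\Phi$ at $(s,z,\zeta(s,z))$. There the segments follow $y(t;z)$ up to $O(|z|^2)$. So (\ref{e7}) gives $\dot f=-\overline W+O(|z|^{d+1})$, which is 2.

For $V=V_2$, the reflection $(y,\xi_y)\mapsto-(y,\xi_y)$ shows that $\Phi(s,z,0)$ is even in $z$. Since this function differs from $S+f$ by $O(|z|^4)$, we get $f_3=0$. Next write $y_k(t;z)=Z_ke^{i\omega_kt}+\bar Z_ke^{-i\omega_kt}$. A cubic monomial $y^\alpha$ expands into nonzero multiples of the monomials $Z^\beta\bar Z^{\alpha-\beta}$, with frequencies $2\omega\cdot\beta-\omega\cdot\alpha$. These frequencies are distinct, because $0\le\beta_k\le3$ and $\omega_k=4^{k-1}$. Hence each such monomial is a multiple of $\overline W$ for some $W=e^{il\theta}y^\alpha$. Taking real parts and using 2 proves 3.

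For 4 and 5, let the metric vary with $\dot g=O(|y|^d)$. Let $\Sigma$ be the set on which the $y$-components of $x$ and $\eta$ vanish. Trajectories with data in $\Sigma$ stay in $y=0$. Thus $\dot\varphi$ vanishes to order $d$ on $\Sigma$, and the vector field in $\mathcal T$ is tangent to $\Sigma$. The coefficients of $\dot{\mathcal T}$ and $\dot{\mathcal D}$ vanish there to order $d-2$. Differentiating (\ref{e8}) gives
\[
\mathcal T\dot b_k=\mathcal D\dot b_{k-1}+\dot{\mathcal D}b_{k-1}-\dot{\mathcal T}b_k ,
\]
with zero initial values. By induction, $\dot b_k$ vanishes to order $d-2-2k$ on $\Sigma$. So the coefficient of $\la^{-k}$ in $\dot B$ vanishes to that order on the critical circle.

The derivative of the integral (\ref{e6}) has the amplitude $i\la\dot\Phi B+\dot B$. Consider a term with the factor $\la^{-k}$ which vanishes to order $l$ on the circle. Its $r$-th stationary phase term has the factor $\la^{-k-r}$ and vanishes to order $l-2r$ at $z=0$. By Proposition \ref{p2}.1 and $m\ge3$, it contributes
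\[
O\big(\la^{-k-(\nu+l+r)/m}\big)
\]
to $\dot I$. Hence $\dot B$ contributes $O(\la^{-(\nu+d-2)/m})$. Of $i\la\dot\Phi B$, all but the term $-i\la\overline Wa_0(s,0)$ contributes $O(\la^{-(\nu+d-m+1)/m})$. Therefore, uniformly in $\kappa$,
\[
\dot I=-i\la^{-(\nu+d-m)/m}\int a_0(s,0)\langle\overline W\rangle_s\,ds+O\big(\la^{-(\nu+d-m+1)/m}\big).
\]
Integration over $\kappa$ proves 4. For a flat change, $d$ can be taken arbitrarily large in these estimates, which proves 5.
\end{proof}

\begin{prop}\label{p6} (Passage to a closed manifold.)
Take finitely many models of dimension $n\ge3$, each satisfying $(*_m)$ for some $m$. Every closed $n$-manifold has a metric with the jets of these models along disjoint curves $\gamma_1,\dots,\gamma_r$, such that
\begin{enumerate}
\item the length $2\pi$ is isolated in the length spectrum and is carried by the $\gamma_i$ only;
\item if $\hat\rho$ is supported near $2\pi$ and equals $1$ in a neighbourhood of $2\pi$, then $\mathcal W_\rho=2\sum_iZ_{\gamma_i}+O(\la^{-\infty})$.
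\end{enumerate}
\end{prop}

\begin{proof}
Embed thin disjoint tubes in a coordinate ball, and extend the model metrics to a metric $g$. Let $\phi\ge0$ vanish exactly on the $\gamma_i$, and be flat there. Put $g_\kappa=e^{\kappa\phi}g$ for $0<\kappa<1$.

Let $\mathcal E(\kappa,x)$ be the $g_\kappa$-energy on the finite dimensional manifold of closed geodesic polygons with $N$ short sides, $N$ large. A closed geodesic of length $2\pi$ gives a critical point of $\mathcal E(\kappa,\cdot)$ on a fixed level. At such a point $\partial_\kappa\mathcal E>0$, unless the geodesic is one of the $\gamma_i$. The part of the level set where $\partial_\kappa\mathcal E>0$ is a smooth hypersurface, and the unwanted geodesics are critical points of its projection to $\kappa$. By Sard's theorem there is a $\kappa$ for which none exist. By $(*_m)$, each $\gamma_i$ is isolated among the closed geodesics of length near $2\pi$. Compactness now gives 1.

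The kernel of $U(t)$ is symmetric, and transposition of a cutoff reverses the momentum. So the two orientations contribute equally, and $Z=2\sum Z_{\gamma_i}+O(\la^{-\infty})$.

It remains to compare $Z$ with $\mathcal W_\rho$. With $u=\la-\la_j$ we have $\la(E-E_j)=u-u^2/2\la$. Take $\psi$ supported near $E$. Taylor's formula and the Weyl bound give, for every $K$,
\[
Z=\sum_{k<K}\la^{-k}\mathcal W_{\rho_k}+O(\la^{n-K}),\qquad\rho_k(u)=\frac{(-u^2/2)^k}{k!}\rho^{(k)}(u).
\]
For $k\ge1$, the function $\hat\rho_k$ is a multiple of $\partial_t^{2k}(t^k\hat\rho)$, and so it vanishes near $2\pi$. Its support therefore misses the length spectrum. Since $\mathcal W$ is smooth at positive times outside the length spectrum \cite{DG}, we have $\mathcal W_{\rho_k}=O(\la^{-\infty})$. This proves 2.
\end{proof}

Note that $\mathcal W_\rho$ always decreases rapidly as $\la\to-\infty$. Rapid decrease as $\la\to+\infty$ therefore means that $\hat\rho\,\mathcal W$ is smooth.

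\begin{proof}[Proof of Theorem \ref{t3}]
Take $\nu=4$ and $V=V_2+\kappa(y_1^4+y_2^4)$. By Proposition \ref{p5}, $f_3=0$ and
\[
f_4=f_4|_{\kappa=0}-\tfrac{3\pi}4\kappa\big((z_1^2+z_2^2)^2+(z_3^2+z_4^2)^2\big).
\]
When $\mp\kappa$ is large, $\pm f_4$ is positive definite for all $s$, and $(*_4)$ holds. By (\ref{e2}), $c_0=\pm iC(\kappa)$. Here $C(\kappa)$ is positive and continuous, and tends to $0$ as $|\kappa|\to\infty$. We can thus choose one value of $\kappa$ of each sign with the same $C(\kappa)$. The two resulting models have opposite $c_0$.

In each model we now remove the other coefficients. Those with odd $j$ vanish by Proposition \ref{p3}. For $j=2,4,\dots$ in turn, add a real multiple of $W=y_1^{j+4}$. Since $\overline W\ge0$ and $\overline W\ne0$, Proposition \ref{p5}.4 and (\ref{e2}) show that this moves $c_j$ through the whole line $e^{\pm i\pi(4+j)/8}\R$. That line contains $c_j$, so we can make $c_j=0$ without changing earlier coefficients.

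Borel's lemma gives a smooth $V$ with the resulting Taylor series. By Proposition \ref{p5}.4, it has $c_j=0$ for all $j\ge1$. The two models have the same index, so their contributions add up to $O(\la^{-\infty})$. Apply Proposition \ref{p6}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Take $\nu=6$. By Proposition \ref{p5}.3, choose the cubic term of $V$ so that $f_3$ is the form (\ref{e3}), with $w=z_1$. Then
\[
Z_\gamma\sim e^{2\pi i\la-i\pi\ind(\gamma)/2}\sum_jc_j\la^{1-j/3}.
\]
Whatever the higher terms of $V$ are, Proposition \ref{p3} gives $c_j\in i^j\R$, and $c_j=0$ for $3\mid j$.

Let $3\nmid j$ and $d=j+3$. Take $W=\chi(\theta)y_1^d$, where $\chi\ge0$ is a bump function concentrated near $\theta=0$. Since $y_1(0;z)=w$ and $\langle w^d\rangle\ne0$, continuity gives
\[
\langle\overline W\rangle=\int\chi(t)\,\big\langle y_1(t;\cdot)^d\big\rangle\,dt\in i^d\R\setminus\{0\}.
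\]
By Proposition \ref{p5}.4, adding real multiples of $W$ moves $c_j$ through $i^{d+1}\R=i^j\R$ and fixes the earlier coefficients. We can therefore arrange $2c_j=r_ji^j$ successively for all $j$ not divisible by 3. Borel's lemma and Proposition \ref{p6} finish the proof.
\end{proof}

Corollary \ref{c2} and Theorem \ref{t3} settle when equal nullity and index rule out cancellation: they do on surfaces and up to nullity three, and they first fail in dimension three and nullity four. For a {\em single} isolated orbit a gap remains. Such an orbit is always detected up to nullity three and can be silent in nullity six. We have not decided nullities four and five, and hence not the case of a single closed geodesic on a three-manifold.

\end{document}
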